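\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Boltzmann-Grad limit for the planar wind-tree model]{Memory and anomalous transport in the Boltzmann-Grad limit of the planar periodic wind-tree model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The periodic wind-tree model is the billiard outside a $\bZ^2$-periodic array of identical convex polygons. We let the size $r$ of the obstacles tend to zero, and measure lengths and times in units of $1/r$. In dimension at least three, Lutsko and Marklof have shown that generic polyhedra lead to a Markov flight process, by a mechanism which is absent in the plane. We prove that the planar limit exists for every convex polygon. It is a deterministic motion in a random environment made of one 3-obstacle configuration for each direction of flight, and it is never the flight process of a linear or generalized Boltzmann equation. For rectangles we also determine the long time behavior, with no restriction on the relative speed of the limits $r\to0$ and $T\to\infty$. The distance reached in $T$ mean free times is $T^{\lambda+o(1)}$ mean free paths. Here $\lambda=2/3$ if the sides are parallel to the axes or to the diagonals of the lattice, while $\lambda$ takes one universal value, strictly larger than $2/3$, for every other orientation.
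\end{abstract}

\maketitle

\section{The wind-tree model}

The wind-tree model was introduced by P. and T. Ehrenfest \cite{Eh} as a variant of the Lorentz gas with polygonal obstacles. Its periodic version goes back to Hardy and Weber \cite{HW}.

Let $K\subset\bR^2$ be a compact convex polygon with $0$ in its interior. For small $r>0$, a point moves at unit speed in
$$
Z_r=\bR^2\setminus(\bZ^2+rK)
$$
and is reflected specularly at the boundary. Let $q_r(t)$ be its position. The mean free path is of order $1/r$, so the Boltzmann-Grad limit concerns the process
\begin{equation}\label{Xr}
X_r(t)=r\,q_r(t/r)\,.
\end{equation}
Its initial position and velocity $(X,\om)$ are drawn from a fixed probability density $f^{in}$ on $\bR^2\times\bS^1$. We ignore trajectories that start inside an obstacle or hit a corner, since their probability tends to $0$.

For circular obstacles this limit is well understood. Caglioti and Golse \cite{CG} observed that a particle leaving an obstacle in a given direction can next hit only three other obstacles. They computed the limiting law of this \emph{3-obstacle configuration}. Assuming that successive configurations become independent, they obtained a generalized Boltzmann equation on an extended phase space, which Marklof and Str\"ombergsson \cite{MS11} derived without any assumption. The limit process spreads like $\sqrt{t\ln t}$ \cite{MT}. The same is true when the small obstacle and long time limits are taken together \cite{BBT}.

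For flat obstacles, Lutsko and Marklof \cite{LM} recently proved that a generalized Boltzmann equation of the same type holds for generic polyhedra in dimension $d\ge3$. They point out that their nonresonance mechanism has no two-dimensional analogue \cite[Remark 3]{LM}. In the plane, the main known results concern obstacles of fixed size. Delecroix, Hubert and Leli\`evre \cite{DHL} found the diffusion rate $2/3$ for rectangles aligned with the lattice. Fougeron \cite{Fou} expressed the rate of generic right-angled models as a Lyapunov exponent of a stratum of quadratic differentials. These theorems are not uniform in the size of the obstacles, and so do not apply to the scaling (\ref{Xr}).

The present paper settles the planar case of the Boltzmann-Grad limit. We keep the 3-obstacle description of \cite{CG}, but a polygon uses it in a different way. A disk sends the particle in a new direction at each collision, where it finds a new configuration. A polygon offers only countably many directions, and the configuration attached to each of them is drawn once and for all. For rectangles, these frozen configurations assemble into a random translation surface. This surface controls the motion at all times beyond the mean free time.

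The results are stated in the next two sections: the limit theorem in Section 2, and the dynamical properties in Section 3. The proofs occupy Sections 4--8.

\section{Main Results I: The Boltzmann-Grad Limit}

\subsection{The collision map}

For each side $e$ of $K$, let $\rho_e$ be the linear reflection whose axis is parallel to $e$. These reflections generate a finite or countable group $W\subset O(2)$. The velocity of the particle is always $w\om$ for some $w\in W$, and a collision with the side $e$ replaces $w$ with $\rho_ew$.

Let $k_\om$ be the rotation taking $\om$ to $(0,1)$, and set
$$
a_t=\diag(e^t,e^{-t})\,,\qquad D_r=\diag(1/r,r)\,.
$$
While the velocity is $w\om$, we use the coordinates
\begin{equation}\label{coord}
(h,y)=D_rk_\om w^{-1}q\,.
\end{equation}
In these coordinates the particle moves upward, at unit speed for the time variable of $X_r$. The obstacles are the translates of $\diag(1,r^2)k_\om w^{-1}K$ by the lattice
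$$
L^r_w=D_rk_\om w^{-1}\bZ^2\,.
$$
As $r\to0$, the obstacle at the origin flattens onto the slit $J_w\times\{0\}$, where $J_w$ is the projection of $k_\om w^{-1}K$ on the first axis.

With finitely many exceptions, each $h\in J_w$ is the abscissa of a point $k_\om w^{-1}p$ on the lower boundary of $k_\om w^{-1}K$, with $p$ interior to a side $e$ of $K$. We define the collision map by
\begin{equation}\label{coll}
C_\om(w,h)=(\rho_ew,h')\,,\qquad h'=\hbox{ abscissa of }k_\om(\rho_ew)^{-1}p\,.
\end{equation}
It describes a collision exactly, for every $r$. Since $\rho_ep-p$ is constant along $e$, the map $h\mapsto h'$ is a translation on the shadow of each side.

\subsection{3-obstacle configurations}

The motion between two collisions is given by the following form of the three-length theorem.

\begin{Lem}[cf. Blank-Krikorian \cite{BK}, Caglioti-Golse \cite{CG}]\label{L3}
Let $L$ be a lattice with no nonzero vector on the coordinate axes, and let $J=[h_-,h_+]$ have length $b>0$. Let $(\alpha,s_+)$ be the lowest vector of $L$ in $(0,b)\times(0,\infty)$, and $(-\beta,s_-)$ the lowest one in $(-b,0)\times(0,\infty)$. Then $\alpha+\beta\ge b$. A point moving upward from $(h,0)$, with $h$ interior to $J$, next meets the interior of a slit of $(J\times\{0\})+L$ after a time $s$ and at a relative abscissa $\hat h$ given by
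$$
(s,\hat h)=
\begin{cases}
(s_-,\,h+\beta)&\hbox{if }h<h_+-\beta\,,\\
(s_++s_-,\,h-\alpha+\beta)&\hbox{if }h_+-\beta<h<h_-+\alpha\,,\\
(s_+,\,h-\alpha)&\hbox{if }h>h_-+\alpha\,.
\end{cases}
$$
\end{Lem}

We need the joint law of these configurations over all $w\in W$. Write $w\sim w'$ if $w'w^{-1}$ is a real multiple of a rational matrix. Let $G=SL_2(\bR)$, and let $\Gamma_w\subset G$ be the stabilizer of $w^{-1}\bZ^2$.

Given a finite set $F\subset W$, choose for each equivalence class $C$ of $F$ a point $g_C$ of $G/\bigcap_{w\in C}\Gamma_w$. These points are chosen independently, according to the Haar probability measures. Set
\begin{equation}\label{Lw}
L_w=g_C\,w^{-1}\bZ^2\,,\qquad w\in C\,.
\end{equation}
These laws are consistent as $F$ increases, so they define a random family of lattices $(L_w)_{w\in W}$. We take it independent of $(X,\om)$.

\begin{Prop}\label{Plat}
As $r\to0$, the family $(X,\om,(L^r_w)_{w\in W})$ converges in law, for the product topology, to $(X,\om,(L_w)_{w\in W})$.
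\end{Prop}

\subsection{The limiting dynamics}

Call \emph{sheet $w$} the torus $\bR^2/L_w$, cut along the slit $J_w\times\{0\}$. A point starts from a uniformly distributed position on the sheet $w=I$, and moves upward at unit speed. When it reaches the slit of sheet $w$ at abscissa $h$, it leaves from the slit of sheet $w'$ at abscissa $h'$, where $(w',h')=C_\om(w,h)$. Let $w(t)$ be the sheet occupied at time $t$, and define
$$
\Xi(t)=X+\int_0^tw(s)\om\,ds\,.
$$

\begin{Thm}\label{Tlim}
For every convex polygon $K$, the process $\Xi$ is almost surely defined for all times, with finitely many collisions in each bounded time interval. As $r\to0$, the process $X_r$ converges in law to $\Xi$ for the topology of locally uniform convergence. The convergence holds jointly with that of the first $n$ collision times, sides hit and abscissas, for each $n$.
\end{Thm}

Each $L_w$ is Haar distributed. Drawing a new lattice at every collision would therefore produce the transition kernel of \cite{CG}, rescaled to the width of $J_w$. This would be the planar counterpart of the process found in \cite{LM}. In the definition of $\Xi$, no lattice is ever drawn again.

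\section{Main Results II: Dynamical Properties of the Limit}

\subsection{Persistence of memory}

Call a random path with reflections (\ref{coll}) a \emph{regular random flight} if it has the two following properties, conditionally on its history up to time $0$ or up to any collision:

\smallskip
\noindent
(i) the law of the duration of the next flight has no atom;

\noindent
(ii) every side of $K$ facing the current velocity is hit next with positive probability.

\smallskip
The process of the linear Boltzmann equation is of this kind. So is the process of the generalized equation built on the kernel of \cite{CG}, because that kernel is a density which is positive for short flights.

\begin{Thm}\label{Tmem}
Let $K$ be any convex polygon, and assume that the law of $\om$ has full support. Then $\Xi$ is not a regular random flight. If the angles of $K$ are rational multiples of $\pi$, then almost surely the times between consecutive collisions take at most $3|W|$ values.
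\end{Thm}

\subsection{Long time limit}

Let $\cQ(1^4)$ be the stratum of quadratic differentials with four simple zeros on surfaces of genus $2$. Let $\lambda_*$ be the top Lyapunov exponent of the Teichm\"uller flow on the first cohomology of these surfaces, for the Masur-Veech measure. We shall see that
$$
\tfrac23<\lambda_*<1\,.
$$
Call a rectangle \emph{aligned} if its sides are parallel either to the axes or to the diagonals of $\bZ^2$.

\begin{Thm}\label{Tlong}
Let $K$ be a rectangle. Set $\lambda=2/3$ if $K$ is aligned, and $\lambda=\lambda_*$ otherwise. Then, for any sequences $r_n\to0$ and $T_n\to\infty$,
\begin{equation}\label{joint}
\frac1{\ln T_n}\ln\max_{0\le t\le T_n}|X_{r_n}(t)-X_{r_n}(0)|\to\lambda\qquad\hbox{in probability.}
\end{equation}
Likewise, $\ln\max_{t\le T}|\Xi(t)-\Xi(0)|/\ln T\to\lambda$ in probability as $T\to\infty$.
\end{Thm}

In the original units, the distance reached by time $t\gg1/r$ is thus $r^{-1}(rt)^{\lambda+o(1)}$. The anomalous regime starts at the mean free time, and is not preceded by any diffusive one. The theorem holds for every rectangle, without exceptional sizes or orientations. In particular, an arbitrarily small tilt of an aligned rectangle increases the exponent by a fixed amount.

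We have no closed formula for $\lambda_*$, and we do not determine the long time behavior for other polygons.

\section{Frozen configurations: a proof of Theorem \ref{Tlim}}

\subsection{Proof of Lemma \ref{L3}}

We may take $J=[0,b]$. Write $\ell_+=(\alpha,s_+)$ and $\ell_-=(-\beta,s_-)$. If $\alpha+\beta<b$, then one of the vectors $\pm(\ell_+-\ell_-)$ contradicts the minimality of $\ell_+$ or of $\ell_-$. Hence $\alpha+\beta\ge b$.

The upward ray from $(h,0)$ meets the open slit attached to $\ell=(\xi,s)$ if and only if $s>0$ and $h-b<\xi<h$. If $h>\alpha$, this holds for $\ell_+$. A lower solution $\ell$ would have $\xi<0$, and then $\ell_+-\ell$ would lie in $(0,b)\times(0,s_+)$, which is impossible. The case $h<b-\beta$ is symmetric.

If $b-\beta<h<\alpha$, then $\ell_++\ell_-$ is a solution. Any solution with $\xi>0$ has $\xi<\alpha$, so it is higher than $\ell_+$. Thus $\ell-\ell_+\in(-b,0)\times(0,\infty)$, which gives $s\ge s_++s_-$. The case $\xi<0$ is symmetric. \qed

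\subsection{Proof of Proposition \ref{Plat}}

We follow the argument used in \cite{MS14} for unions of lattices. Fix a finite set $F\subset W$, with classes $C_1,\dots,C_N$, and let $\Gamma_i=\bigcap_{w\in C_i}\Gamma_w$. The commensurator of $SL_2(\bZ)$ in $GL_2(\bR)$ consists of the real multiples of rational matrices. So the $\Gamma_i$ are lattices in $G$, and they are pairwise incommensurable.

By Ratner's theorem \cite{Ra}, the closure of the diagonal $G$-orbit of the base point in $\prod_iG/\Gamma_i$ is a finite volume orbit of a connected group containing the diagonal. Such a group is a product of diagonal blocks. If $i\ne j$ were in the same block, $\Gamma_i\cap\Gamma_j$ would be a lattice. The orbit is therefore dense.

Shah's theorem \cite{Sh} states that, when the orbit is dense, the expanding translates of absolutely continuous measures on a horocycle or a circle in it become equidistributed. Hence $(D_rk_\om\Gamma_i)_{i\le N}$ converges in law to the product of the Haar measures, for every absolutely continuous law of $\om$. We may weight this law by any bounded nonnegative function of $(X,\om)$, which gives the asserted independence. \qed

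\subsection{Convergence of trajectories}

Replace $f^{in}$ with its average over the cells of $r\bZ^2$. The $L^1$ error tends to $0$. The initial position modulo $\bZ^2$ is now uniform, and independent of $\om$ and of the cell. Its image in $\bR^2/L_I^r$ is uniform as well. By Proposition \ref{Plat} and Skorokhod's representation theorem, we may assume that $X$, $\om$, all the lattices and the starting point converge almost surely.

Almost surely, no $L_w$ has a nonzero vector on an axis, and no side of any $k_\om w^{-1}K$ is vertical. Then the slits are disjoint and all flights are finite. Given $\om$ and the lattices, the abscissa of the $n$th collision is a piecewise translation of the initial abscissa, with countably many pieces. So the limiting trajectory almost surely never meets a slit at the abscissa of a vertex.

Each limiting flight is therefore a compact vertical segment which ends at a continuity point of $C_\om$. It stays at a positive distance from all slits except those at its ends. The obstacles converge to the slits, and a convex obstacle cannot be hit twice in succession. By induction on $n$, for small $r$ the first $n$ collisions occur on the same sides as in the limit, and their times and abscissas converge.

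It remains to exclude an accumulation of collision times. By absolute continuity, we may assume that $\om$ is uniform. For Liouville distributed initial data, Santal\'o's formula gives the mean number of collisions of $X_r$ during $[0,T]$ as
$$
\frac{T\,|\partial K|}{\pi(1-r^2|K|)}\,.
$$
By Fatou's lemma, the limiting trajectory has finitely many collisions before time $T$, almost surely. Locally uniform convergence follows, and Theorem \ref{Tlim} is proved. \qed

\section{Proof of Theorem \ref{Tmem}}

By Lemma \ref{L3}, the complete flights on a given sheet have at most three durations. This proves the last assertion, since $W$ is finite when the angles are rational multiples of $\pi$.

For the first assertion, we look for a finite word of sides and an open set $O\subset\bS^1$ with two properties. The product of the corresponding reflections must be $I$. For $\om\in O$, each side of the word must face the velocity produced by the previous ones.

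If $K$ has two parallel sides, the word made of these two sides will do. Otherwise, by Carath\'eodory's theorem, three outward normals of $K$ are the outward normals of a triangle. Inscribe this triangle in the unit circle of $\mathbf C$, with vertices $e^{it_j}$, where $t_1<t_2<t_3<t_4=t_1+2\pi$. The normals are $n_j=e^{i(t_j+t_{j+1})/2}$. For $v_j=-ie^{it_j}$ one has
$$
v_j\cdot n_j=-\sin\tfrac12(t_{j+1}-t_j)<0\,,\qquad \rho_{e_j}v_j=-n_j^2\,\overline{v_j}=v_{j+1}\,,
$$
and $v_4=v_1$. A product of three reflections of the plane is a reflection, so its square is $I$. Hence the word $e_1e_2e_3e_1e_2e_3$ and a small neighborhood $O$ of $v_1$ have the required properties.

Suppose that $\Xi$ is a regular random flight. By (ii), with positive probability $\om\in O$ and the first collisions follow this word four times in a row. On this event some sheet carries four complete flights, and two of them have the same duration. By (i), this has probability zero. The contradiction proves the theorem. \qed

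\section{The renormalized surface}

From now on, $K$ is a rectangle centered at $0$, with side vectors $v_1,v_2$. If $\rho$ is the reflection with axis $\bR v_1$, then $W=\{\pm I,\pm\rho\}$. The rectangle is aligned if and only if $\rho\bZ^2=\bZ^2$. By absolute continuity, it suffices to prove Theorem \ref{Tlong} for uniformly distributed $\om$.

\subsection{Unfolding}

Given $r\ge0$, $\om$, and unimodular lattices $L,L'$, take two copies of $\bR^2/L$ labelled $\pm I$ and two copies of $\bR^2/L'$ labelled $\pm\rho$. From each of them remove the parallelogram $\diag(1,r^2)k_\om K$, assumed to be embedded. For $r=0$ it is a slit, each shore of which consists of two sides.

Glue each side coming from $v_1$ in sheet $w$, by translation, to the opposite side in sheet $\rho w$. Glue each side coming from $v_2$ to the opposite side in sheet $-\rho w$. The result is a translation surface $Y(r,\om,L,L')$ with four cone points of angle $6\pi$, hence of genus $5$. We set
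$$
Y_r=Y(r,\om,L^r_I,L^r_\rho)\,,\qquad Y_0=Y(0,\om,L_I,L_\rho)\,.
$$
Thus $Y_r=D_rk_\om S_r$, where $S_r$ is the usual unfolding of the billiard and does not depend on $\om$. The vertical flow on $Y_r$ is the billiard flow, in the time scale of $X_r$. We normalize all areas to $4$; this changes lengths by a harmless factor $1+O(r^2)$.

Fix a unit vector $\xi$ parallel to a side of $K$. The coordinate $\xi\cdot X_r$ is obtained by integrating the closed form $\gamma=r\,d(\xi\cdot q)$ along the vertical flow. Its class $[\gamma]\in H^1(S_r;\bR)$ does not depend on $\om$. On the sheet $w$ of $Y_r$, (\ref{coord}) gives
\begin{equation}\label{gamma}
\gamma=\xi\cdot wk_\om^{-1}(r^2dh,\,dy)\,.
\end{equation}
We write $\|\gamma\|_Y$ for the Hodge norm of $[\gamma]$ on a surface $Y$.

\begin{Lem}\label{Lconv}
As $r\to0$, the surface $Y_r$ converges in law to $Y_0$ in the stratum $\cH(2,2,2,2)$. Moreover, the random variables $\ln\|\gamma\|_{Y_r}$ are tight.
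\end{Lem}

\begin{proof}
Almost surely, $L_I$ and $L_\rho$ have no horizontal vector, and the four sides of the slit have positive length. Triangulate each sheet of $Y_0$, with vertices at the corners. Every edge vector is an integer combination of the two side vectors and of a basis of the lattice. The triangulation therefore persists for nearby parameters, including small $r>0$, and its edges vary continuously.

By Proposition \ref{Plat}, $Y_r$ converges in law to $Y_0$, jointly with the class of (\ref{gamma}). The limiting form equals $(\xi\cdot w\om)\,dy$ on sheet $w$. It has a nonzero period there almost surely.
\end{proof}

\subsection{The displacement bundle}

Each of these surfaces has two commuting involutions,
$$
\tau(z,w)=(z,-w)\,,\qquad\sigma(z,w)=(-z,w)\,.
$$
The involution $\tau$ is a translation without fixed points, so $Y/\tau\in\cH(2,2)$. The involution $\sigma$ fixes three points on each sheet. Having $12$ fixed points, it is hyperelliptic, and acts as $-1$ on cohomology. The product $\sigma\tau$ fixes exactly the four cone points. Hence $Y/\sigma\tau\in\cQ(1^4)$, and $Y$ is its orienting double cover.

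Since $\tau^*\gamma=-\gamma$, the class of $\gamma$ belongs to
$$
H=\ker(\tau^*+1)=H^1(Y/\sigma\tau;\bR)\,.
$$
We now define a connected affine invariant manifold $\cM$ containing all the $Y_r$ and $Y_0$, and a flat bundle $H'$ over it containing $[\gamma]$. Dimensions are complex, and are counted before normalizing the area.

\smallskip
\noindent
\emph{If $K$ is not aligned}, $\cM$ is the locus of orienting covers of $\cQ(1^4)$, and $H'=H$. Here $\dim\cM=6$.

\smallskip
\noindent
\emph{If $K$ is aligned}, then $L=L'$, and $W$ acts freely by permuting the sheets, with quotient in $\cH(2)$. Let $\cM$ be the connected component of the locus of such covers that contains these surfaces. There is only one, since shrinking the hole shows that the parameter set is connected. Here $\dim\cM=4$, and $\cM$ is the locus studied in \cite{DHL}. The space $H$ splits into two eigenspaces of $W$, of rank $2$. We let $H'$ be the one containing $[\gamma]$.

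\smallskip
As usual, we pass to a connected finite cover of $\cM$ on which $H'$ is a genuine vector bundle. Let $\nu$ be the affine probability measure on $\cM$, or its lift. It is ergodic for $a_t$.

\begin{Lem}\label{Lexp}
The top Lyapunov exponent of $H'$ is the number $\lambda$ of Theorem \ref{Tlong}. The bundle $H'$ has no nonzero proper measurable $G$-invariant subbundle. Besides, $\frac23<\lambda_*<1$.
\end{Lem}

\begin{proof}
In the aligned case, the exponents of $H'$ are $\pm\frac23$, by \cite{DHL}. A $G$-invariant line subbundle would have exponent $0$, because $a_t$ is conjugate to $a_{-t}$. So there is none.

In the other case, the top exponent is $\lambda_*$ by definition. The stratum $\cQ(1^4)$ is the complement of a hypersurface in a vector bundle over the moduli space of genus $2$ curves. Hence the monodromy of $H$ has finite index in $Sp_4(\bZ)$. For flat pieces of the Hodge bundle not containing the tautological plane, the algebraic hull is the Zariski closure of the monodromy \cite{EFW}. The hull is therefore $Sp_4(\bR)$, which is irreducible.

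For a stratum of quadratic differentials with singularities of orders $d_j$, let $\Lambda^\pm$ be the sums of the nonnegative exponents on the even and odd parts of the cohomology of the orienting cover. By \cite[Theorem 2]{EKZ},
$$
\Lambda^--\Lambda^+=\frac14\sum_{d_j\ \rm odd}\frac1{d_j+2}\,.
$$
The surface $Y/\tau$ is the orienting cover of a sphere with two simple zeros and six simple poles. So the sum for $H^1(Y/\tau)$ is $\frac14(\frac23+6)=\frac53$. This space is also the odd part for $\cQ(1^4)$. The two nonnegative exponents of $H$ therefore add up to $\frac53-\frac13=\frac43$.

These two exponents are distinct, because the Lyapunov spectra of strata of quadratic differentials are simple \cite{BDGGS}. Thus $\lambda_*>\frac23$. Finally $\lambda_*<1$, because the exponent $1$ occurs only in the tautological plane \cite{For}.
\end{proof}

\subsection{The limiting surface is generic}

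The law of $Y_0$ is singular with respect to $\nu$, since $Y_0$ always has horizontal saddle connections. The following weaker property will suffice.

\begin{Lem}\label{Lavoid}
If $\cN\subsetneq\cM$ is an affine invariant submanifold, then $Y_0\notin\cN$ almost surely.
\end{Lem}

\begin{proof}
By (\ref{Lw}), $L_I=g\bZ^2$ and $L_\rho=g'\rho\bZ^2$. Here $g'=g$ if $\rho\sim I$, and $g,g'$ are independent otherwise. In a period chart, the real parts of the periods of $Y_0$ are an injective linear function of the following vector:
$$
\big(\hbox{abscissas of }k_\om v_1\hbox{ and }k_\om v_2\,;\ \hbox{first row of }g\,;\ \hbox{first row of }g'\hbox{ if }\rho\not\sim I\big)\,.
$$
This vector lies in $\bR^m$, with $m=4$ if $\rho\sim I$ and $m=6$ otherwise. Its first two coordinates run through an ellipse, and the other ones have a density given $\om$. So it lies in any given proper linear subspace with probability $0$.

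Suppose that $Y_0\in\cN$ with positive probability. Locally, $\cN$ is a finite union of complexifications of real linear subspaces. The preceding remark then gives $\dim\cN\ge m$. This is a contradiction if $K$ is aligned or if $\rho\not\sim I$, since $m=\dim\cM$ in both cases.

There remains the case where $\rho\sim I$ and $\rho\bZ^2\ne\bZ^2$. Then $\dim\cN$ is $4$ or $5$. The finite map $Y\mapsto Y/\tau$ sends $\cN$ onto an affine invariant submanifold of $\cH(2,2)$ of the same dimension. In a stratum with two zeros, the dimension is twice the rank, plus $0$ or $1$ (see \cite{Wr}). So this submanifold has rank $2$.

By the classification of Aulicino and Nguyen \cite{AN}, every surface in a rank $2$ submanifold of $\cH(2,2)$ has an involution with derivative $-I$ and four fixed points. The surface $Y_0/\tau$ is also hyperelliptic, and its hyperelliptic involution has eight fixed points. The product of these two involutions is a nontrivial translation automorphism of $Y_0/\tau$.

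Almost surely the lattices have no horizontal vector. The horizontal saddle connections of $Y_0/\tau$ are then exactly the sides of the slits. Their complement consists of two slit tori, with period lattices $L_I$ and $L_\rho$, and the automorphism permutes these two pieces. If it preserves a piece, it acts there as a translation of the torus preserving the slit, and is the identity. If it exchanges them, then $L_I=L_\rho$, that is, $\rho\bZ^2=\bZ^2$. Both alternatives are excluded.
\end{proof}

\section{Growth of the displacement class}

Let $u_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. We use the two following theorems.

\smallskip
\noindent
\textbf{Uniform equidistribution} (Eskin-Mirzakhani-Mohammadi \cite[Section 2]{EMM}). \emph{Given $\Phi\in C_c(\cM)$ and $\eps>0$, there are finitely many proper affine invariant submanifolds $\cN_j\subset\cM$ with the following property. For every compact set $F\subset\cM\setminus\bigcup_j\cN_j$, all sufficiently large $\ell$, and all $Y\in F$,}
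$$
\left|\frac1\ell\int_0^\ell\!\!\int_0^1\Phi(a_tu_sY)\,ds\,dt-\int\Phi\,d\nu\right|<\eps\,.
$$

\smallskip
\noindent
\textbf{Invariant lifts} (Bonatti-Eskin-Wilkinson \cite{BEW}). \emph{Suppose that $H'$ has no nonzero proper measurable $G$-invariant subbundle. Let $m$ be a probability measure on the projective bundle $\bP(H')$ which projects to $\nu$ and is invariant under all $a_t$ and $u_s$. Then $m$ is carried by $\bP(E_1)$, where $E_1$ is the top Oseledets subbundle.}

\smallskip
Limits of circle averages are analyzed in a similar way for a fixed surface in \cite{CE,BEW}. In our problem the surface $S_r$ degenerates as $r\to0$. Lemmas \ref{Lconv} and \ref{Lavoid} allow us to start the analysis at the mean free time instead.

\begin{Prop}\label{Pgrow}
Let $r_n\to0$ and $\ell_n\to\infty$, and let $\Phi\in C_c(\cM)$. Then, in probability,
$$
\frac1{\ell_n}\int_0^{\ell_n}\Phi(a_tY_{r_n})\,dt\to\int\Phi\,d\nu\,,\qquad
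\frac1{\ell_n}\ln\|\gamma\|_{a_{\ell_n}Y_{r_n}}\to\lambda\,.
$$
\end{Prop}

\begin{proof}
Write $\om=(\cos\theta,\sin\theta)$, and let $p_n(\theta)\in\bP(H')$ be the pair formed by $Y_{r_n}$ and the line of $[\gamma]$. Let $m_n$ be the law of $a_tp_n(\theta)$, where $\theta$ and $t\in[0,\ell_n]$ are uniform and independent. Since $[\gamma]$ does not depend on $\theta$, we have, with $r=r_n$,
\begin{equation}\label{rot}
a_tp_n(\theta+\delta)=
\begin{pmatrix}\cos\delta&r^{-2}e^{2t}\sin\delta\\-r^2e^{-2t}\sin\delta&\cos\delta\end{pmatrix}a_tp_n(\theta)\,.
\end{equation}

\smallskip
\noindent
\underline{Step 1:} the projection of $m_n$ converges to $\nu$.

For $s\in[0,1]$, put $\delta=\arctan(sr^2)$. For $t=0$, the matrix in (\ref{rot}) equals $bu_s$, with
$$
b=\begin{pmatrix}\cos\delta&0\\-r^2\sin\delta&1/\cos\delta\end{pmatrix}.
$$
As $r\to0$, $a_tba_{-t}\to I$ uniformly in $t\ge0$ and $s\in[0,1]$. The law of $\theta$ is invariant under translations, and $\Phi$ is uniformly continuous. Hence
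$$
\int\Phi\,dm_n=\mathbf E\left[\frac1{\ell_n}\int_0^{\ell_n}\!\!\int_0^1\Phi(a_tu_sY_{r_n})\,ds\,dt\right]+o(1)\,.
$$
Given $\eps$, take the submanifolds $\cN_j$ of the equidistribution theorem. By Lemma \ref{Lavoid}, some compact set $F$ disjoint from them contains $Y_0$ in its interior, relative to $\cM$, with probability larger than $1-\eps$. By Lemma \ref{Lconv}, $Y_{r_n}\in F$ with probability larger than $1-\eps$ for large $n$. Therefore $\int\Phi\,dm_n\to\int\Phi\,d\nu$.

In particular, the $m_n$ are tight on $\bP(H')$. Any limit is $a_t$-invariant, because $\ell_n\to\infty$. Its projection on the finite cover of $\cM$ is then invariant and absolutely continuous, so it equals $\nu$ by ergodicity.

\smallskip
\noindent
\underline{Step 2:} every limit $m$ of $(m_n)$ is carried by $\bP(E_1)$.

Fix $s$, and take $\delta=sr^2e^{-2t}$ in (\ref{rot}). The matrix converges to $u_s$, uniformly in $t\ge0$. Hence $m$ is also $u_s$-invariant. The theorem on invariant lifts applies, by Lemma \ref{Lexp}.

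\smallskip
\noindent
\underline{Step 3:} concentration.

Define a function on $\bP(H')$ by
$$
\psi(Y,\bR f)=\frac{d}{dt}\ln\|f\|_{a_tY}\Big|_{t=0}\,.
$$
It is continuous, and $|\psi|\le1$ by \cite{For}.

Let $\Theta_n$ be any sets of angles with probability at least $\eta>0$. Let $m_n'$ be defined like $m_n$, with $\theta$ conditioned to lie in $\Theta_n$. Then $m'_n\le m_n/\eta$. Along a subsequence, $m_n\to m$ and $m'_n\to m'\le m/\eta$, and $m'$ is an $a_t$-invariant probability measure. Its projection is $\nu$, by ergodicity, and it is carried by $\bP(E_1)$. On $\bP(E_1)$, the time averages of $\psi$ tend to $\lambda$ almost everywhere, by Oseledets' theorem. Thus
$$
\int\Phi\,dm'=\int\Phi\,d\nu\,,\qquad\int\psi\,dm'=\lambda\,.
$$

Suppose that the time average of $\Phi$ or of $\psi$ over $[0,\ell_n]$ did not converge in probability to the corresponding value. Along a subsequence, it would deviate by a fixed amount, in a fixed direction, on sets $\Theta_n$ of probability bounded below. This contradicts the last display. Finally,
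$$
\int_0^{\ell_n}\psi(a_tp_n)\,dt=\ln\|\gamma\|_{a_{\ell_n}Y_{r_n}}-\ln\|\gamma\|_{Y_{r_n}}\,,
$$
and the last term is tight by Lemma \ref{Lconv}.
\end{proof}

\section{Proof of Theorem \ref{Tlong}}

We pass from cohomology to trajectories by a finite time version of the deviation argument of Zorich \cite{Zo} and Forni \cite{For}; see also \cite{DHL}. Say that a closed $1$-form has \emph{size at most $c$} on a translation surface if it is locally the differential of a $c$-Lipschitz function. By (\ref{gamma}), $\gamma$ has size at most $2$ on $Y_r$. Applying $a_t$ multiplies sizes by at most $e^{|t|}$.

\smallskip
\noindent
\underline{Step 1:} a reference neighborhood.

There are a nonempty, relatively compact open set $V\subset\cM$ and a constant $C\ge2$ such that every $Y\in V$ has the following properties.

\smallskip
\noindent
(a) The diameter of $Y$ is at most $C$, and every class $f\in H^1(Y;\bR)$ has a representative of size at most $C\|f\|_Y$.

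\smallskip
\noindent
(b) Every vertical segment of length $C$ avoiding the cone points contains subsegments which, once closed by horizontal segments of length at most $C$, give cycles $c_i$ satisfying $\|f\|_Y\le C\max_i|f(c_i)|$ for all $f$.

\smallskip
Indeed, choose $Y_*\in\cM$ with no horizontal or vertical saddle connection. Near $Y_*$, property (a) is obtained from forms that are constant on each triangle of a fixed triangulation.

For (b), represent $Y_*$ by zippered rectangles over a horizontal segment. Crossing a rectangle vertically and closing along the base gives a cycle, and these cycles generate the homology. The return map to the base is a minimal interval exchange. Hence, for some $n_0$, each of its orbits of length $n_0$ visits every interval. As there is no vertical saddle connection, a small perturbation changes neither the combinatorics of the rectangles nor the list of itineraries of length $n_0$. This gives (b).

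\smallskip
\noindent
\underline{Step 2:} a good event.

Fix $0<\eps<1/10$, and write $T=T_n$, $\ell=\ln T_n$ and $Y=Y_{r_n}$. Apply Proposition \ref{Pgrow} to the sequences $c\ell$, for $c$ in a sufficiently fine finite subset of $(0,2]$. Take $\Phi\ge0$ nonzero and supported in $V$. Since $|\psi|\le1$, the two following statements hold with probability tending to $1$:
\begin{equation}\label{good1}
\big|\ln\|\gamma\|_{a_tY}-\lambda t\big|\le\eps\ell\qquad\hbox{for all }t\in[0,2\ell]\,,
\end{equation}
\begin{equation}\label{good2}
\hbox{each subinterval of $[0,2\ell]$ of length $\eps\ell$ contains a $t$ with $a_tY\in V$.}
\end{equation}
We work on this event. Consider any vertical trajectory of length $T$ on $Y$ that avoids the cone points. Let $M_\xi$ be the maximum of $|\int\gamma|$ over its initial subsegments.

\smallskip
\noindent
\underline{Step 3:} the upper bound.

Let $N=\lceil1/\eps\rceil+1$ and $t_0=0$. By (\ref{good2}), choose $t_j\in[(j-1)\eps\ell,j\eps\ell]$ with $a_{t_j}Y\in V$, for $1\le j\le N$. Then $\ell\le t_N\le(1+2\eps)\ell$.

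Set $\gamma_0=\gamma$. By (a) and (\ref{good1}), for $1\le j\le N$ the class $[\gamma]$ has a representative $\gamma_j$ of size at most $CT^{\lambda+3\eps}$ on $a_{t_j}Y$. Write $\gamma_{j-1}-\gamma_j=dU_j$. Since $t_j-t_{j-1}\le2\eps\ell$, the form $dU_j$ has size at most $2CT^{\lambda+5\eps}$ on $a_{t_j}Y$. So the oscillation of $U_j$ is at most $2C^2T^{\lambda+5\eps}$.

On $a_{t_N}Y$, the whole trajectory has length at most $1$. From $\gamma=\gamma_N+\sum_jdU_j$ we deduce that
$$
M_\xi\le CT^{\lambda+3\eps}+2NC^2T^{\lambda+5\eps}\,.
$$

\smallskip
\noindent
\underline{Step 4:} the lower bound.

By (\ref{good2}), choose $t\in[(1-2\eps)\ell,(1-\eps)\ell]$ with $a_tY\in V$. On $a_tY$ the trajectory has length at least $T^\eps$, which exceeds $C$ for large $n$. By (b) and (\ref{good1}), one of the cycles $c_i$ satisfies
$$
\Big|\int_{c_i}\gamma\Big|\ge C^{-1}T^{\lambda-3\eps}\,.
$$
The horizontal part of $c_i$ has length at most $Ce^{-t}$ on $Y$, so it contributes at most $2C$. The vertical part contributes at most $2M_\xi$. Hence
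$$
2M_\xi\ge C^{-1}T^{\lambda-3\eps}-2C\,.
$$

\smallskip
\noindent
\underline{Step 5:} conclusion.

For the billiard trajectory, $M_\xi=\max_{t\le T}|\xi\cdot(X_{r_n}(t)-X_{r_n}(0))|$. The bounds above hold for both directions $\xi$ of the sides of $K$, and $\eps$ is arbitrary. This proves (\ref{joint}).

Finally, suppose that the assertion on $\Xi$ fails. Then there are $\eta>0$ and $T_n\to\infty$ such that
$$
\Big|\frac1{\ln T_n}\ln\max_{t\le T_n}|\Xi(t)-\Xi(0)|-\lambda\Big|>\eta
$$
with probability larger than $\eta$. For each $n$, this inequality defines an open set of paths. By Theorem \ref{Tlim}, there is $r_n<1/n$ for which $X_{r_n}$ satisfies it with probability larger than $\eta$. This contradicts (\ref{joint}), and completes the proof. \qed

\end{document}
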